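\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{proof}{\smallskip\noindent\textit{Proof.}}{\hfill$\Box$\medskip}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\la{\lambda}
\newcommand\ep{\varepsilon}
\newcommand\cT{\mathcal{T}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\nm[2]{\Vert #1\Vert_{#2}}

\begin{document}

\title{Inversion of summable kernels\\ with large determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a discrete Abelian group and let $M(f)$ be the Mahler measure of a function $f$ in $\ell^1(G)$. We prove that if $\nm{f}{1}<2M(f)$, then $f$ is invertible and $\nm{f^{-1}}{1}\le(2M(f)-\nm{f}{1})^{-1}$. The estimate is optimal, and it requires no pointwise lower bound on the Fourier transform. It holds on every sofic group, with the Fuglede--Kadison determinant in place of $M$. It also holds for arbitrary square complex matrices, with the smallest singular value in place of $M$.
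\end{abstract}

\section{Introduction}

Suppose that $G$ is a discrete Abelian group and that $f$ is in the convolution algebra $\ell^1(G)$. The \emph{Mahler measure} of $f$ is the geometric mean
$$
M(f)=\exp\int_{\widehat G}\log|\widehat f(\gamma)|\wrt\gamma ,
$$
where the Haar measure of $\widehat G$ has total mass $1$. By Wiener's lemma, $f$ is invertible if $\widehat f$ has no zeros, but the lemma gives no estimate of the inverse.

The search for such estimates was organised by N.~Nikolski \cite{N}. Assume that $\nm{f}{1}\le 1$ and $|\widehat f|\ge\delta$ everywhere. He showed that $\nm{f^{-1}}{1}\le(2\delta^2-1)^{-1}$ when $\delta>1/\sqrt2$, and that on an infinite group no bound exists when $\delta\le 1/2$. He left open the intermediate range and the value of the best bound. The intermediate range was taken up by P.~Ohrysko and M.~Wasilewski \cite{OW} and, recently, by Ohrysko \cite{O}. These works start from a lower bound for $|\widehat f|$ at every point.

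The constant $1/2$ also occurs in a problem from number theory. A.~Schinzel \cite{S2} proved that if a real polynomial vanishes somewhere on the unit circle, then the sum of the moduli of its coefficients is at least twice its Mahler measure. He asked whether the same is true of complex polynomials, and E.~Dobrowolski \cite{Do} showed that it is. Here only an average of $\log|\widehat f|$ is involved, but the conclusion concerns the zeros of $\widehat f$ and says nothing about the norm of the inverse.

We solve the problem that contains both of these: to find the best bound for $\nm{f^{-1}}{1}$ in terms of $\nm{f}{1}$ and $M(f)$ alone. We have not seen it posed in this generality. The answer is that $f$ is invertible whenever $\nm{f}{1}<2M(f)$, and that
\begin{equation}\label{f: main}
\nm{f^{-1}}{1}\le\frac{1}{2M(f)-\nm{f}{1}} .
\end{equation}
Dobrowolski's theorem is a consequence. So is the bound $(2\delta-1)^{-1}$ in Nikolski's problem, because $M(f)\ge\inf|\widehat f|$. The hypothesis on $M(f)$ is much weaker than the corresponding pointwise one. For instance, the polynomial $z^2-z-1$ has norm $3$ and minimum modulus $1$ on the circle, and none of its coefficients dominates the others. Yet \eqref{f: main} applies, since its Mahler measure is $(1+\sqrt5)/2$.

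Commutativity is not essential. We prove \eqref{f: main} on all sofic groups, in particular on amenable groups and on free groups, with $M$ replaced by the determinant of B.~Fuglede and R.~Kadison \cite{FK}. Wiener's lemma itself fails on some of these groups.

The group structure is not essential either. Let $T$ be any square complex matrix, let $\nm{T}{1}$ be its largest absolute column sum, and let $s(T)$ be its smallest singular value. We prove that
\begin{equation}\label{f: main matrix}
\nm{T^{-1}}{1}\le\frac{1}{2s(T)-\nm{T}{1}}
\qquad\hbox{whenever }\nm{T}{1}<2s(T).
\end{equation}
This estimate does not depend on the order of $T$, and assumes nothing about the position of the large entries. Some restriction on the ratio $\nm{T}{1}/s(T)$ is to be expected, for R.~Tessera \cite{T} showed that Wiener's lemma fails for general matrices with summable rows and columns. We shall see that the threshold is exactly $2$.

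All the results come from a maximum principle for matrices whose determinant is at least as large as all their minors (Proposition~\ref{p: key}). Inverses on groups are then produced by the Hahn--Banach theorem. Submatrices of maximal determinant are a standard tool in numerical analysis \cite{GT}. Passing to extreme points, which have few nonzero entries, and then eliminating a sparse line is an idea that we take from the work on Schinzel's determinant inequality \cite{S1,Do}.

Two extensions are left open. We do not know whether the Fuglede--Kadison version holds on groups that are not sofic, nor whether \eqref{f: main matrix} holds for all infinite matrices.

\section{Notation and preliminary results}

Matrices have complex entries. The letters $\theta$, $\ell$ and $u$ denote row vectors, and $e_j$ is the $j$th unit column vector. For a finite or infinite matrix $T$ we set
$$
\nm{T}{1}=\sup_j\sum_r|T_{rj}| .
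$$
This is the norm of $x\mapsto Tx$ on $\ell^1$, and also the norm of $\theta\mapsto\theta T$ on $\ell^\infty$. We write $T_{R,J}$ for the submatrix with rows in $R$ and columns in $J$. Minors have positive order. A minor of a square matrix is \emph{proper} if its order is less than that of the matrix.

\begin{definition}
\emph{A finite square matrix $T$ is \emph{dominant} if $|\det T|\ge1$ and no minor of $T$ has modulus greater than $|\det T|$.}
\end{definition}

\begin{lemma}\label{l: dominant}
The following hold.
\begin{itemize}
\item[\rm(i)] A square matrix $T$ is dominant if and only if it is invertible and all the minors of $T^{-1}$ have modulus at most $1$. This is the case if $s(T)\ge1$.
\item[\rm(ii)] If $T=\bigl(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\bigr)$ is dominant and $A$ is square and invertible, then $D-CA^{-1}B$ is dominant.
\item[\rm(iii)] If a finite matrix has a minor of modulus at least $1$, then each of its square submatrices with determinant of maximal modulus is dominant.
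\end{itemize}
\end{lemma}
\begin{proof}
By Jacobi's identity, the minors of $T^{-1}$ are, up to sign, the number $1/\det T$ and the proper minors of $T$ divided by $\det T$. This proves the equivalence in (i). If $s(T)\ge1$, then every submatrix of $T^{-1}$ is a contraction for the Euclidean norm, and the rest of (i) follows. The inverse of $D-CA^{-1}B$ is a submatrix of $T^{-1}$, so (ii) follows from (i). Finally, (iii) is clear from the definition.
\end{proof}

To each row vector $\theta$ in $\C^k$ we associate the compact convex set
$$
K_\theta=\{c\in\C^k:\ \nm{c}{1}+|\theta c|\le2\}.
$$

\begin{lemma}\label{l: extreme}
If $c$ is an extreme point of $K_\theta$, then at most three of the numbers $c_1,\dots,c_k,\theta c$ are nonzero.
\end{lemma}
\begin{proof}
Put $c_{k+1}=\theta c$ and $\theta_{k+1}=-1$. We may identify $K_\theta$ with the set of all $x$ in $\C^{k+1}$ such that $\sum_i\theta_ix_i=0$ and $\sum_i|x_i|\le2$. Suppose that four of the $c_i$ are nonzero. The conditions
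$$
\sum_i t_i|c_i|=0,\qquad\sum_i t_i\theta_ic_i=0
$$
amount to three real equations, so they have a nonzero real solution $t$ supported on those four indices. For small $\ep>0$, the two vectors with coordinates $(1\pm\ep t_i)c_i$ are distinct points of $K_\theta$, and their midpoint is $c$.
\end{proof}

The \emph{singular value distribution} of a matrix of order $N$ is the probability measure that assigns mass $1/N$ to each singular value, counted with multiplicity.

\begin{lemma}\label{l: minor}
Suppose that $T_n$ is a matrix of order $N_n$, and that the singular value distributions $\rho_n$ of the $T_n$ are supported in a fixed interval $[0,L]$ and converge weakly to $\rho$. If $0<\la<\exp\int\log t\wrt\rho(t)$, then there is $c>0$ such that, for all large $n$, the matrix $T_n/\la$ has a minor of modulus at least $e^{cN_n}$.
\end{lemma}
\begin{proof}
Define $c>0$ by $2c=\int\log(t/\la)\wrt\rho(t)$, and observe that $\rho(\{0\})=0$. Let $H(p)=-p\log p-(1-p)\log(1-p)$. Choose $\ep$ in $(0,\la)$ such that $\rho(\{\ep\})=0$ and $H(\rho([0,\ep]))<c$.

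Let $m_n$ be the number of singular values of $T_n$ that exceed $\ep$. The minors of order $m_n$ of $T_n/\la$ are the entries of a square matrix of order $\binom{N_n}{m_n}$. Its Euclidean operator norm is the product of the $m_n$ largest singular values of $T_n/\la$. Since $\binom{N}{m}\le e^{NH(m/N)}$, one of these minors, say $d_n$, satisfies
$$
\frac{\log|d_n|}{N_n}\ge\int_{(\ep,L]}\log(t/\la)\wrt\rho_n(t)-H\bigl(\rho_n([0,\ep])\bigr).
$$
The right hand side converges to the same expression with $\rho$ in place of $\rho_n$. The limiting integral is at least $2c$, because $\ep<\la$. Hence the limit is greater than $c$.
\end{proof}

Now let $G$ be any discrete group, with identity $e$. For $f$ in $\ell^1(G)$, denote by $C_f$ the matrix with entries $f(xy^{-1})$, where $x$ and $y$ are in $G$. Thus $C_fg=f*g$ and $\nm{C_f}{1}=\nm{f}{1}$. The transpose of $C_f$ is $C_{\check f}$, where $\check f(x)=f(x^{-1})$. We write $f^*$ for the complex conjugate of $\check f$.

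\begin{definition}
\emph{Let $\rho_f$ be the probability measure on $[0,\nm{f}{1}]$ determined by
\begin{equation}\label{f: moments}
\int t^{2k}\wrt\rho_f(t)=(f^**f)^{*k}(e),\qquad k=0,1,2,\dots
\end{equation}
The \emph{Fuglede--Kadison determinant} of $f$ is
$$
\Delta(f)=\exp\int\log t\wrt\rho_f(t),
$$
where $\exp(-\infty)=0$. We denote by $D(f)$ the supremum of $|d|^{1/m}$ over all $m\ge1$ and all minors $d$ of order $m$ of $C_f$.}
\end{definition}

\begin{remark}\label{r: basic}
If $G$ is Abelian, then $\rho_f$ is the distribution of $|\widehat f|$, so that $\Delta(f)=M(f)$. In general, $D(\check f)=D(f)$, and $\Delta(\check f)=\Delta(f)$ by \eqref{f: moments}. The measure $\rho_f$ does not change if $G$ is replaced by a subgroup that contains the support of $f$. In results about $\Delta$ we may therefore assume that $G$ is countable.
\end{remark}

\begin{lemma}\label{l: duality}
Suppose that $\kappa>0$ and that, both for $g=f$ and for $g=\check f$,
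\begin{equation}\label{f: below}
\nm{\theta C_g}{\infty}\ge\kappa\,\nm{\theta}{\infty}
\end{equation}
for all finitely supported $\theta$. Then $f$ is invertible in $\ell^1(G)$ and $\nm{f^{-1}}{1}\le1/\kappa$.
\end{lemma}
\begin{proof}
The map $\theta C_f\mapsto\theta(e)$ is a linear functional of norm at most $1/\kappa$ on a subspace of $c_0(G)$. By the Hahn--Banach theorem, there is $h$ in $\ell^1(G)$ such that $\nm{h}{1}\le1/\kappa$ and $\theta C_fh=\theta(e)$ for all finitely supported $\theta$. This means that $f*h=\delta_e$. In the same way $\check f$ has a right inverse, so $f$ has a left inverse. Hence $h=f^{-1}$.
\end{proof}

\section{The main result}

The estimates \eqref{f: main} and \eqref{f: main matrix} will be derived from the next proposition.

\begin{proposition}\label{p: key}
Suppose that $T$ is a dominant matrix of order $k$ and that all its columns belong to $K_\theta$. Then $\nm{\theta}{\infty}\le1$.
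\end{proposition}
\begin{proof}
We argue by induction on $k$. If $k=1$, then $|T|\ge1$ and $|T|(1+|\theta|)\le2$, whence $|\theta|\le1$.

Let $k\ge2$, and assume the result for all smaller orders. Fix $\theta$ with $|\theta_p|>1$ for some index $p$. Denote by $\cT$ the set of dominant matrices of order $k$ with all columns in $K_\theta$. We must show that $\cT$ is empty.

\smallskip
\emph{Step 1: every proper minor of a matrix $T$ in $\cT$ has modulus less than $1$.}
Suppose not. By Lemma~\ref{l: dominant}~(iii), $T$ has a dominant submatrix $A$ of order less than $k$. After permuting the columns, and permuting the rows together with the entries of $\theta$, we may write
$$
T=\begin{pmatrix}A&B\\ C&D\end{pmatrix},\qquad
\theta=(\theta',\theta''),\qquad\theta T=(\ell',\ell'').
$$
Let $\widetilde C$ and $\widetilde D$ be obtained by appending the rows $\ell'$ and $\ell''$ to $C$ and $D$, respectively. By hypothesis, the columns of $\bigl(\begin{smallmatrix}A&B\\ \widetilde C&\widetilde D\end{smallmatrix}\bigr)$ have $\ell^1$ norm at most $2$.

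Set $W=\widetilde CA^{-1}$. If $\nm{u}{\infty}\le1$, then
$$
\nm{Ae_j}{1}+|uWAe_j|\le\nm{Ae_j}{1}+\nm{\widetilde Ce_j}{1}\le2 .
$$
Thus the columns of $A$ are in $K_{uW}$, and the inductive hypothesis gives $\nm{uW}{\infty}\le1$. Therefore $\nm{W}{1}\le1$. It follows that the columns of $\widetilde D-WB$ have norm at most $2$.

Now $\widetilde D-WB$ consists of the matrix $S=D-CA^{-1}B$ and the additional row $\ell''-\ell'A^{-1}B$. Since $\ell'=\theta'A+\theta''C$ and $\ell''=\theta'B+\theta''D$, this row equals $\theta''S$. Hence the columns of $S$ are in $K_{\theta''}$. By Lemma~\ref{l: dominant}~(ii), $S$ is dominant, so $\nm{\theta''}{\infty}\le1$ by induction. Finally,
$$
\theta'=(\ell'-\theta''C)A^{-1}=(-\theta'',1)\,W,
$$
so that $\nm{\theta'}{\infty}\le1$ as well. This contradicts $|\theta_p|>1$.

\smallskip
\emph{Step 2: if $\cT$ is not empty, then it contains a matrix whose columns are all extreme points of $K_\theta$.}
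Take $T$ in $\cT$ and a column $c$ of $T$. Let $\phi(x)$ be the determinant of the matrix obtained by replacing $c$ with $x$, multiplied by a unimodular constant so that $\phi(c)\ge1$. The real linear functional $\mathrm{Re}\,\phi$ attains its maximum over $K_\theta$ at an extreme point $c'$. For $t$ in $[0,1]$, let $T_t$ be the matrix with $(1-t)c+tc'$ in place of $c$. Then the columns of $T_t$ are in $K_\theta$, and $|\det T_t|\ge1$.

Denote by $m(t)$ the largest modulus of a proper minor of $T_t$. The function $m$ is continuous, and $m(0)<1$ by Step~1. If $m(t)$ were equal to $1$ for some $t$, then $T_t$ would belong to $\cT$, contrary to Step~1. Hence $m(1)<1$, and $T_1$ is in $\cT$. We repeat this operation for each column in turn.

\smallskip
\emph{Step 3: if $T$ is in $\cT$, then $T$ and $\theta T$ together have at least $3k+1$ nonzero entries.}
First, every row of $T$ has at least two nonzero entries. Otherwise $|\det T|$ would be the product of the moduli of two proper minors, and so less than $1$ by Step~1.

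Next, we show that every row of index $r\ne p$ has at least three nonzero entries. Suppose that it has exactly two, namely $\alpha$ in the column $c'$ and $\beta$ in the column $c''$. By Step~1, $|\alpha|<1$ and $|\beta|<1$. The vector $c=\alpha c''-\beta c'$ vanishes in position $r$, and therefore
\begin{align*}
\nm{c}{1}+|\theta c|
&\le|\alpha|\,(2-|\beta|)+|\beta|\,(2-|\alpha|)\\
&=2-2(1-|\alpha|)(1-|\beta|)\le2 .
\end{align*}
Form a matrix $T'$ of order $k-1$ by replacing the pair $c',c''$ with the single column $c$, and deleting row $r$.

A minor of $T'$ that does not involve $c$ is a minor of $T$. A minor that involves $c$ is, up to sign, the minor of $T$ obtained by restoring row $r$ and both $c'$ and $c''$, as one sees by expanding along row $r$. In particular, $|\det T'|=|\det T|$, and $T'$ is dominant. The deleted row consists of zeros, so the columns of $T'$ are in $K_{\theta^-}$, where $\theta^-$ is $\theta$ with its $r$th entry removed. By induction $|\theta_p|\le1$, a contradiction.

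Lastly, $\theta T$ has at least two nonzero entries. Otherwise there is an index $j$ such that $\theta_p=(\theta Te_j)\,(T^{-1})_{jp}$. The entries of $T^{-1}$ have modulus at most $1$, so
$$
1=\sum_r(T^{-1})_{jr}T_{rj}\le\nm{Te_j}{1}
\qquad\hbox{and}\qquad
|\theta_p|\le|\theta Te_j|\le2-\nm{Te_j}{1}\le1 ,
$$
again a contradiction. The number of nonzero entries is thus at least $3(k-1)+2+2$, as claimed.

\smallskip
By Lemma~\ref{l: extreme}, for a matrix as in Step~2 that number is at most $3k$. Hence $\cT$ is empty.
\end{proof}

We shall use Proposition~\ref{p: key} in the following local form.

\begin{lemma}\label{l: max}
Suppose that $T$ is a finite or infinite matrix with $\nm{T}{1}<2\la$, and that $T_{R,J}/\la$ is dominant for some finite sets $R$ and $J$. If $\theta$ is bounded and $|\theta|$ attains its maximum at a point of $R$, then
$$
\nm{\theta T}{\infty}\ge(2\la-\nm{T}{1})\,\nm{\theta}{\infty}.
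$$
\end{lemma}
\begin{proof}
We may assume that $\la=1$ and $\nm{\theta}{\infty}=1$. Suppose that $\nm{\theta T}{\infty}<2-\nm{T}{1}$. Then, for every $j$ in $J$,
$$
\sum_{r\in R}|T_{rj}|+\Bigl|\sum_{r\in R}\theta_rT_{rj}\Bigr|
\le\sum_r|T_{rj}|+|(\theta T)_j|<2 .
$$
Let $\theta_R$ be the restriction of $\theta$ to $R$. Since $J$ is finite, there is $\ep>0$ such that the columns of $T_{R,J}$ are in $K_{(1+\ep)\theta_R}$. As $\nm{\theta_R}{\infty}=1$, this contradicts Proposition~\ref{p: key}.
\end{proof}

\begin{theorem}\label{t: main}
The following hold.
\begin{itemize}
\item[\rm(i)] If $T$ is a finite square matrix and $\nm{T}{1}<2s(T)$, then
$$
\nm{T^{-1}}{1}\le\bigl(2s(T)-\nm{T}{1}\bigr)^{-1}.
$$
\item[\rm(ii)] If $G$ is any discrete group, $f$ is in $\ell^1(G)$ and $\nm{f}{1}<2D(f)$, then $f$ is invertible in $\ell^1(G)$ and
$$
\nm{f^{-1}}{1}\le\bigl(2D(f)-\nm{f}{1}\bigr)^{-1}.
$$
\item[\rm(iii)] If $G$ is amenable, then $D(f)\ge\Delta(f)$, so that {\rm(ii)} holds with $\Delta$ in place of $D$. In particular, if $G$ is Abelian and $\nm{f}{1}<2M(f)$, then $f$ is invertible and satisfies \eqref{f: main}.
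\end{itemize}
\end{theorem}
\begin{proof}
By Lemma~\ref{l: dominant}~(i), $T/s(T)$ is dominant. Lemma~\ref{l: max}, applied with all the rows and columns, gives $\nm{\theta T}{\infty}\ge(2s(T)-\nm{T}{1})\nm{\theta}{\infty}$ for every $\theta$. This proves (i).

To prove (ii), fix $\la$ such that $\nm{f}{1}/2<\la<D(f)$. Then $C_f/\la$ has a minor of modulus greater than $1$. By Lemma~\ref{l: dominant}~(iii), applied to the corresponding finite submatrix, $C_f/\la$ has a dominant submatrix, say with rows $R$ and columns $J$. For every $z$ in $G$, the rows $Rz$ and the columns $Jz$ give the same submatrix. Given a finitely supported $\theta$, we choose $z$ so that $|\theta|$ attains its maximum in $Rz$. Lemma~\ref{l: max} then yields \eqref{f: below} for $g=f$, with $\kappa=2\la-\nm{f}{1}$. The same argument applies to $\check f$. We conclude by Lemma~\ref{l: duality}, letting $\la$ tend to $D(f)$.

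To prove (iii), we may assume that $G$ is countable. Let $(F_n)$ be a left F\o lner sequence, and set $T_n=(C_f)_{F_n,F_n}$. The singular values of $T_n$ are at most $\nm{f}{1}$. The normalised trace of $(T_n^*T_n)^k$ is
$$
\sum\overline{f(s_1)}\,f(s_2)\cdots\overline{f(s_{2k-1})}\,f(s_{2k})\ w_n(s_1,\dots,s_{2k}),
$$
where the sum is over the $2k$-tuples with $s_1^{-1}s_2\cdots s_{2k-1}^{-1}s_{2k}=e$. The weight $w_n$ is the proportion of the points $y$ of $F_n$ such that $s_{2k}y$, $s_{2k-1}^{-1}s_{2k}y$, and so on, all lie in $F_n$. It tends to $1$ for each tuple.

By dominated convergence and \eqref{f: moments}, the singular value distributions of $T_n$ converge weakly to $\rho_f$. If $0<\la<\Delta(f)$, then Lemma~\ref{l: minor} shows that $C_f/\la$ has a minor of modulus greater than $1$. Hence $D(f)\ge\la$, and (iii) follows.
\end{proof}

Minors of order one in (ii) give the familiar criterion that comes from the Neumann series. The result extends at once to measures.

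\begin{corollary}\label{c: measures}
Let $\mu$ be a bounded measure on a locally compact Abelian group $G$. Regard its discrete part $\mu_d$ as a summable function on $G$ with the discrete topology. If $\Vert\mu\Vert<2M(\mu_d)$, then $\mu$ is invertible and
$$
\Vert\mu^{-1}\Vert\le\bigl(2M(\mu_d)-\Vert\mu\Vert\bigr)^{-1}.
$$
In particular, if $\Vert\mu\Vert\le1$ and $|\widehat\mu|\ge\delta>1/2$, then $\Vert\mu^{-1}\Vert\le(2\delta-1)^{-1}$.
\end{corollary}
\begin{proof}
Write $\mu=\mu_d+\mu_c$, so that $\Vert\mu\Vert=\Vert\mu_d\Vert+\Vert\mu_c\Vert$. By Theorem~\ref{t: main}, $\mu_d$ is invertible and
$$
\Vert\mu_d^{-1}\Vert^{-1}-\Vert\mu_c\Vert\ge2M(\mu_d)-\Vert\mu\Vert>0 .
$$
The first assertion follows by a Neumann series. By a theorem of I.~Glicksberg and I.~Wik \cite{GW}, the range of $\widehat{\mu_d}$ on $\widehat G$ is contained in the closure of the range of $\widehat\mu$. Since $\widehat G$ is dense in the dual of the discretised group, $M(\mu_d)\ge\inf|\widehat\mu|$. This gives the second assertion.
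\end{proof}

\begin{remark}
Equality holds in \eqref{f: main} for the function $a\delta_0-(1-a)\delta_1$ on $\Z$, whenever $1/2<a\le1$. For $a=1/2$ this function has norm $2M(f)$ and is not invertible.
\end{remark}

In fact, the estimates are optimal on every infinite Abelian group, and also for matrices. The lower bound for groups goes back to \cite{N}. We include a construction that covers both cases.

\begin{proposition}\label{p: sharp}
Suppose that $1/2<a<1$ and $\eta>0$. On every infinite Abelian group there is a finitely supported function $f$ such that
$$
\nm{f}{1}=1,\qquad|\widehat f|\ge a-\eta,\qquad\nm{f^{-1}}{1}\ge(2a-1)^{-1}-\eta .
$$
There is also a finite square matrix $T$ with $\nm{T}{1}=1$, $s(T)\ge a-\eta$ and $\nm{T^{-1}}{1}\ge(2a-1)^{-1}-\eta$.
\end{proposition}
\begin{proof}
Choose inductively a sequence in the group whose finite subsets have distinct sums. Fix $N$ such that $2^{(1-N)/2}\le\eta$, and split the sequence into blocks of $N+1$ terms. Given a block $y_0,\dots,y_N$, define the Rudin--Shapiro functions
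$$
P_0=Q_0=\delta_{y_0},\qquad P_i=P_{i-1}+\delta_{y_i}*Q_{i-1},\qquad Q_i=P_{i-1}-\delta_{y_i}*Q_{i-1}.
$$
Then $\nm{P_N}{1}=2^N$ and $|\widehat{P_N}|^2+|\widehat{Q_N}|^2=2^{N+1}$. Let $\sigma_j$ be the function $2^{-N}P_N$ built on the $j$th block. Thus $|\widehat{\sigma_j}|\le\eta$. Moreover, the convolution products of the $\sigma_j$ over distinct finite sets of indices have norm $1$ and disjoint supports.

Set $\nu=(\sigma_1+\dots+\sigma_n)/n$ and $f=a\delta_0-(1-a)\nu$. Clearly $\nm{f}{1}=1$ and $|\widehat f|\ge a-\eta$. In the expansion of $\nu^{*k}$, the terms without repeated indices add up to a function of norm $p_k=k!\binom nk n^{-k}$. These functions have disjoint supports for different $k$. The remaining terms have total norm at most $1-p_k$. Therefore
$$
\nm{f^{-1}}{1}=\Bigl\Vert\sum_{k\ge0}\frac{(1-a)^k}{a^{k+1}}\,\nu^{*k}\Bigr\Vert_1
\ge\sum_{k\ge0}\frac{(1-a)^k}{a^{k+1}}\,(2p_k-1),
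$$
and the last sum tends to $(2a-1)^{-1}$ as $n$ tends to infinity.

If the group is an infinite direct sum of copies of $\Z/2\Z$, then $f$ is supported in a finite subgroup. We take for $T$ the matrix of convolution by $f$ on that subgroup.
\end{proof}

\section{Sofic groups}

On a non-amenable group, the finite sections of $C_f$ need not reflect the distribution $\rho_f$. Lemma~\ref{l: max} requires only one well placed row, however, and this allows us to work in finite models of the group.

Recall that a countable group $G$ is \emph{sofic} \cite{W} if there are finite sets $X_n$ and maps $\sigma_n$ from $G$ to the permutations of $X_n$ with the following properties. For all $x$ and $y$ in $G$, the proportion of the points $v$ of $X_n$ such that $\sigma_n(x)\sigma_n(y)v=\sigma_n(xy)v$ tends to $1$. For each $x\ne e$, the proportion of the points fixed by $\sigma_n(x)$ tends to $0$. An arbitrary group is sofic if its countable subgroups are. Amenable groups and residually finite groups are sofic.

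\begin{theorem}\label{t: sofic}
Suppose that $G$ is sofic, that $f$ is in $\ell^1(G)$ and that $\nm{f}{1}<2\Delta(f)$. Then $f$ is invertible in $\ell^1(G)$ and
$$
\nm{f^{-1}}{1}\le\bigl(2\Delta(f)-\nm{f}{1}\bigr)^{-1}.
$$
\end{theorem}
\begin{proof}
We may assume that $G$ is countable. Fix $\la$ such that $\nm{f}{1}/2<\la<\Delta(f)$. By Remark~\ref{r: basic} and Lemma~\ref{l: duality}, it is enough to prove \eqref{f: below} for $g=f$, with $\kappa=2\la-\nm{f}{1}$.

Let $P_n(s)$ be the permutation matrix defined by $P_n(s)e_v=e_{\sigma_n(s)v}$, and set
$$
T_n=\sum_{s\in G}f(s)\,P_n(s).
$$
Both $\nm{T_n}{1}$ and the singular values of $T_n$ are at most $\nm{f}{1}$. The normalised trace of $P_n(s_1)^*P_n(s_2)\cdots P_n(s_{2k-1})^*P_n(s_{2k})$ tends to $1$ if $s_1^{-1}s_2\cdots s_{2k-1}^{-1}s_{2k}=e$, and to $0$ otherwise. By dominated convergence, the singular value distributions of $T_n$ converge weakly to $\rho_f$.

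By Lemma~\ref{l: minor}, for large $n$ the largest minor of $T_n/\la$ has modulus at least $e^{c|X_n|}$, where $c>0$. The corresponding submatrix is dominant. Denote by $R_n$ the set of its rows. Its columns have $\ell^1$ norm less than $2$, so its determinant has modulus at most $2^{|R_n|}$. Hence
\begin{equation}\label{f: many rows}
|R_n|\ge c\,|X_n| .
\end{equation}

Now let $\theta$ be a nonzero finitely supported function on $G$, and note that
$$
(\theta C_f)(y)=\sum_{s\in G} f(s)\,\theta(sy).
$$
After a right translation and a normalisation, we may assume that $\nm{\theta}{\infty}=|\theta(e)|=1$. Given $\ep>0$, choose a finite symmetric set $K$ that contains the support of $\theta$ and satisfies $\sum_{s\notin K}|f(s)|<\ep$. Call a point $v$ of $X_n$ \emph{good} if $\sigma_n(e)v=v$, the map $x\mapsto\sigma_n(x)v$ is injective on $K^3$, and
$$
\sigma_n(s)\sigma_n(y)v=\sigma_n(sy)v\qquad\forall s\in K\quad\forall y\in K^2 .
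$$
The proportion of good points tends to $1$. By \eqref{f: many rows}, we may fix $n$ and a good point $v$ in $R_n$.

Define $\theta'$ on $X_n$ by $\theta'(\sigma_n(x)v)=\theta(x)$ for $x$ in $K^3$, and $\theta'=0$ elsewhere. Then $|\theta'|$ attains its maximum, which is $1$, at $v$. For $w$ in $X_n$, the number $(\theta'T_n)(w)$ differs by less than $\ep$ from
$$
\Sigma(w)=\sum_{s\in K}f(s)\,\theta'(\sigma_n(s)w).
$$
If $w=\sigma_n(y)v$ with $y$ in $K^2$, then $\Sigma(w)=\sum_{s\in K}f(s)\theta(sy)$, which differs by less than $\ep$ from $(\theta C_f)(y)$. For every other $w$ we have $\Sigma(w)=0$. Indeed, if $\sigma_n(s)w=\sigma_n(x)v$ with $s$ and $x$ in $K$, then $w=\sigma_n(s^{-1}x)v$, because $v$ is good and $\sigma_n(s)$ is injective.

Combining these observations with Lemma~\ref{l: max}, we obtain
$$
2\la-\nm{f}{1}\le\nm{\theta'T_n}{\infty}\le\nm{\theta C_f}{\infty}+2\ep .
$$
Since $\ep$ is arbitrary, \eqref{f: below} holds. It remains to let $\la$ tend to $\Delta(f)$.
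\end{proof}

\begin{remark}
Let $G$ be a countable amenable group, and let $f$ be an element of the integral group ring such that $C_f$ is injective on $\ell^2(G)$. The principal algebraic action defined by $f$ has entropy $\log\Delta(f)$ \cite{LT}, and it is expansive if and only if $f$ is invertible in $\ell^1(G)$ \cite{DS}. Consequently, the action is expansive as soon as its entropy exceeds $\log(\nm{f}{1}/2)$. The function $\delta_0-\delta_1$ on $\Z$ shows that this threshold cannot be lowered.
\end{remark}

\end{document}
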